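# Optimal model-free carving after arbitrary selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Data splitting is valid after any selection procedure, but it discards the pilot data. Carving recovers the information left in the pilot data, but beyond parametric models it has been justified only under structural assumptions on the selection. We show that the generality of splitting and the efficiency of carving can be had together. Our pivot is a weighted average of splitting p-values over the re-splits of the data that reproduce the selection. Given the selection, it is uniform up to an error $N^{-1/2+1/q+o(1)}$, where $N$ is the holdout size and the target variable has $q>2$ moments. This bound does not involve the selection rule, the dimension, or the probability of the selected outcome. The resulting interval is never longer than the corresponding splitting interval. For bounded variables, every selection rule, and outcomes of non-vanishing probability, the test is asymptotically most powerful among tests that are similar over independent observations with a common mean. For Gaussian data of any dimension and convex selection, the pivot reproduces the exact optimal pivot without knowing the covariance, even at rare outcomes.

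## 1. Introduction

An investigator who chooses a question on pilot data, and then collects a holdout sample, has two standard options. Data splitting answers the question with the holdout alone. It needs no model and no description of how the question was chosen. Carving, due to Fithian, Sun and Taylor [7], uses both samples and conditions on the selection outcome. In exponential families it gives uniformly most powerful unbiased tests, and it typically improves strictly on splitting.

Panigrahi [18] asked whether carving survives without the model. She showed that a Gaussian carved pivot stays asymptotically valid for certain explicit selection rules in fixed dimension, including some rare outcomes. Two larger questions remain. Can the pilot data be reused under assumptions as weak as those needed for splitting? If so, what is the best that can be done?

This paper answers both questions with one pivot. Its validity does not rest on a Gaussian approximation of the pilot data, which is generally unavailable after an arbitrary selection. It rests on a central limit theorem for the holdout and on the fact that the split was random.

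### 1.1 Notation

We write $\phi$, $\Phi$ and $\bar\Phi=1-\Phi$ for the standard normal density, distribution function and survival function, and $z_\alpha=\bar\Phi^{-1}(\alpha)$. The $L^q$ norm of a random variable is $\|\cdot\|_q$. For a set of indices $I$, let $X_I=(X_i)_{i\in I}$. The letters $C$ and $c$ denote positive constants that may change from line to line and do not depend on the sample size.

### 1.2 Organization

Section 2 constructs the pivot and reviews related work. Section 3 establishes its validity and compares it with splitting. Section 4 establishes its optimality. Section 5 treats regression coefficients and computation, and Section 6 concludes. Proofs are in the Appendix.

## 2. A carved pivot from re-splitting

### 2.1 The setting

Let $X_1,\dots,X_n$ be independent observations in an arbitrary measurable space, arranged in uniformly random order. The first $m$ form the pilot and the other $N=n-m$ form the holdout.

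A possibly randomized algorithm is run on the pilot. Let $\mathcal S$ be the event that it returns the outcome at hand, and suppose that $\mathbb P(\mathcal S)>0$. For a set $I$ of $m$ observations, let $s(X_I)\in[0,1]$ be the probability that the algorithm returns this outcome when run on $X_I$ in random order. The function $s$ is any symmetric measurable function.

The outcome determines a real function $f$, and the target is its mean. For example, $f$ may be the coordinate with the largest pilot mean, or the difference in loss between two selected predictors from a prespecified list.

**Assumption 1.** For some $q\in(2,\infty]$, $\kappa<\infty$ and $\sigma>0$, and for every $i$,
$$\mathbb E f(X_i)=\theta,\qquad \operatorname{Var} f(X_i)\ge\sigma^2,\qquad \|f(X_i)-\theta\|_q\le\kappa\sigma .$$

The observations need not be identically distributed.

### 2.2 The Gaussian pivot is an average of splitting p-values

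Suppose for now that there are $m$ pilot and $J$ holdout observations from $\mathcal N(\mu,\Sigma)$, with $\Sigma$ known and invertible. Let $f$ be linear with variance $\sigma^2$, and let $s$ depend only on the pilot sum.

Let $\mathbf V$ be the sum of all observations, and let $\mathbf R$ be its residual after regression on $f(\mathbf V)$. Let $Z$ and $H$ be the pilot and holdout sums of $(f-\theta)/(\sigma\sqrt J)$, and put $V=Z+H$. The Gaussian carved pivot $\mathrm{Piv}^{G}(\theta)$ is the survival function of $V$ given $(\mathbf R,\mathcal S)$, evaluated at the observed $V$. It yields the uniformly most powerful unbiased one-sided selective test [7].

**Proposition 1.** *Let $g$ be the law of $Z$ given $(\mathbf R,\mathcal S)$. The law of $Z$ given $(\mathbf V,\mathcal S)$ is proportional to $\phi(V-z)\,g(dz)$, and*
$$\mathrm{Piv}^{G}(\theta)=\int\bar\Phi(V-z)\,g(dz)=\frac{\mathbb E[\bar\Phi(H)/\phi(H)\mid \mathbf V,\mathcal S]}{\mathbb E[1/\phi(H)\mid \mathbf V,\mathcal S]} .$$

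The last expression averages the splitting p-value $\bar\Phi(H)$, with weight $1/\phi(H)$, given a sufficient statistic. Without a model, the sufficient statistic is the unordered sample. Conditioning on it amounts to re-splitting the data.

### 2.3 The model-free pivot

Return to Section 2.1. Fix an integer $2\le k\le N/4$ and a number $L\ge1$.

1. Let $\hat\sigma^2$ be the empirical variance of $f$ over the last $k$ holdout observations.
2. Independently draw $J$ uniformly from $\{N-2k+1,\dots,N-k\}$ and $U$ uniformly from $[0,1]$. The *pool* consists of the pilot and the first $J$ holdout observations.
3. For each $m$-subset $I$ of the pool, define its holdout statistic and its *window*,
$$H_I(\theta)=\frac{\sum_{i\in \mathrm{pool}\setminus I}\{f(X_i)-\theta\}}{\hat\sigma\sqrt J},\qquad W_I=\Big\lfloor U+\frac{\sum_{i\in I}f(X_i)}{L\hat\sigma\sqrt N}\Big\rfloor .$$
4. Let $W$ be the window of the actual pilot, and put $w_I=s(X_I)\mathbf 1\{W_I=W\}$.

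Our pivot is
$$\mathrm{Piv}(\theta)=\frac{\sum_I w_I\,\bar\Phi(H_I(\theta))/\phi(H_I(\theta))}{\sum_I w_I/\phi(H_I(\theta))}. \tag{2.1}$$
If $\hat\sigma=0$, we set it to $1/2$.

Call $I$ *admissible* if $w_I>0$. Since $J\ge N/2$, any two admissible splits satisfy
$$|H_I-H_{I'}|\le 2L. \tag{2.2}$$
This control of the weights is the purpose of the window. The *default tuning* is
$$k=\lfloor N/\log N\rfloor,\qquad L=(\log N)^{1/3}.$$
It leaves only $o(N)$ observations outside the pool.

### 2.4 Contributions and related developments

The asymptotic theory of conditional inference in [15, 25, 26] approximates the statistics that drive the selection by Gaussian vectors. Panigrahi [18] reaches outcomes of probability $\exp\{-o(n^{1/3})\}$ for her multivariate pivot. She assumes a fixed dimension, a known covariance, exponential moments and further large-deviation conditions. Her passage from Gaussian randomization to an actual subsample requires an additional convergence hypothesis. Bakshi, Gao, Gao and Panigrahi [1] remove restrictions on the selection probability for a particular exponential mechanism applied to asymptotically linear statistics.

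For black-box selection, Liu, Markovic-Voronov and Taylor [13] learn the selection probability from bootstrap samples. Their guarantee assumes an asymptotically normal summary that is sufficient for the selection, a smooth selection probability, and accurate learning. The guarantee of Liu and Panigrahi [14] is stated in terms of the accuracy of a learned transport map. Thinning methods [19, 22] extend the reach of splitting, but they too discard what was used for selection. See [17] for a recent review.

Our validity theorem requires none of these structural conditions. Our optimality theorem is a nonparametric counterpart of the one in [7]. To our knowledge, no earlier result identifies the optimal conditional test for arbitrary selection rules in a nonparametric model.

Several ingredients have precedents. Averaging a second-stage estimator given a sufficient statistic and the selection goes back to Cohen and Sackrowitz [5]. Multicarving [24] aggregates Gaussian carved p-values across splits, whereas (2.1) fixes one outcome and conditions on it. The length bound in Theorem 2 was proved for Gaussian carving by Kivaranovic and Leeb [11]. Randomizing $J$ adapts the pinning argument of Montanari [16] and of Raghavendra and Tan [21], which we combine with Stein's method [4].

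## 3. Validity for every selection rule

### 3.1 Main results

**Theorem 1 (Uniform conditional validity).** *Under Assumption 1, for every $\alpha\in(0,1)$,*
$$\big|\mathbb P(\mathrm{Piv}(\theta)\le\alpha\mid\mathcal S)-\alpha\big|\le C\,e^{3L^2}\,\frac{\sqrt N}{k^{1-1/q}},$$
*where $C$ depends only on $\alpha$, $q$ and $\kappa$. With the default tuning, the bound is $N^{-1/2+1/q+o(1)}$.*

The bound is free of $s$, $\mathbb P(\mathcal S)$, $m$ and the sample space. The algorithm may be discontinuous, the dimension may exceed $n$, and the outcome may be arbitrarily rare. For bounded $f$, the rate is the Berry–Esseen rate of splitting up to a factor $N^{o(1)}$.

It follows that
$$\mathrm{CI}=\{\theta':\ \alpha/2<\mathrm{Piv}(\theta')\le1-\alpha/2\}$$
has conditional coverage $1-\alpha$, up to an error of the same order.

**Theorem 2 (Never longer than splitting).** *For every dataset with $\hat\sigma>0$ and at least one admissible split,*
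$$\phi\big(\Phi^{-1}(\mathrm{Piv}(\theta))\big)\le\frac{\hat\sigma}{\sqrt J}\,\mathrm{Piv}'(\theta)\le3L\qquad\text{for all }\theta. \tag{3.1}$$
*Hence $\mathrm{CI}$ is an interval of length at most $2z_{\alpha/2}\hat\sigma/\sqrt J$. It is strictly shorter unless all admissible splits have the same sum of $f$.*

This upper bound is the length of the splitting interval based on the $J=(1-o(1))N$ holdout observations in the pool.

### 3.2 Main tool

The decision $\mathbf 1\{\mathrm{Piv}\le\alpha\}$ is the Bayes rule for guessing whether $H\ge z_\alpha$ from the unordered pool. The relevant losses are the two branches of the solution to Stein's equation. Let $r_j$ be the Bayes risk when $J=j$. The next lemma bounds the error in level by the increase in risk caused by mixing one more observation into the pool.

**Lemma 1.** *Let $\mathrm{Piv}_j$ be the pivot when $J=j$. Under Assumption 1, there are $\Lambda=Ce^{3L^2}$ and numbers $r_j\in[0,\Lambda]$ with the following property. For $N-2k<j\le N-k$, we have $\delta_j:=r_j-r_{j-1}+C\Lambda/N\ge0$ and*
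$$\big|\mathbb P(\mathrm{Piv}_j(\theta)\le\alpha\mid\mathcal S)-\alpha\big|\le C\sqrt N\,\Lambda^{1/q}\delta_j^{1-1/q}+C\Lambda k^{-1/2+1/q}.$$

A single increment may be large. The increments telescope, however, so their average is $O(\Lambda/k)$ for every selection rule.

## 4. Optimality

Throughout this section, $n\to\infty$, $m\le CN$, and the tuning is the default one. The sample space, the algorithm, $f$ and the distributions may all change with $n$.

### 4.1 Main results

Let $f$ be uniformly bounded, and consider testing $\theta=\theta_0$ against $\theta>\theta_0$. Let $\mathcal Q_n(\delta)$ be the set of laws of independent observations with $\mathbb Ef(X_i)=\theta_0$ and $\operatorname{Var}f(X_i)\ge\delta$ for all $i$. Call a sequence of tests $\varphi_n$ *asymptotically similar* if, for every $\delta>0$,
$$\sup_{Q\in\mathcal Q_n(\delta)}\big|\mathbb E_Q[(\varphi_n-\alpha)\mathbf 1_{\mathcal S}]\big|\to0. \tag{4.1}$$

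Similarity is the consequence of unbiasedness that underlies the optimality theory in [7]. The splitting test satisfies (4.1). By Theorem 1, so does
$$\varphi_n^*=\mathbf 1\{\mathrm{Piv}(\theta_0)\le\alpha\}.$$
A competing test may use the split and all internal randomness of the algorithm. It may also be tailored to the selection rule and to the alternative.

**Theorem 3 (Optimality for every selection rule).** *Let the observations be i.i.d. from $P_n'$, where $\operatorname{Var}_{P_n'}f$ is bounded away from zero and $\sqrt N(\mathbb E_{P_n'}f-\theta_0)\to t\in(0,\infty)$. For every sequence of selection rules and every asymptotically similar $\varphi_n$,*
$$\liminf_n\ \mathbb E\big[(\varphi_n^*-\varphi_n)\mathbf 1_{\mathcal S}\big]\ge0 .$$
*In particular, if $\liminf_n\mathbb P(\mathcal S)>0$, then*
$$\liminf_n\big\{\mathbb E[\varphi_n^*\mid\mathcal S]-\mathbb E[\varphi_n\mid\mathcal S]\big\}\ge0.$$

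Replacing $f$ by $-f$ gives the same result in the other direction. The selection rule need not have a limit, and it need not depend on the data through finitely many statistics.

**Remark 1.** The null in (4.1) is the model of Theorem 1, in which the observations may have different distributions. The proof uses this freedom. We make no claim against tests that are similar only over i.i.d. nulls.

The next theorem compares our pivot with a competitor that knows the data to be i.i.d. Gaussian and knows the covariance. It covers rare outcomes as well.

**Theorem 4 (No price for dropping the Gaussian model).** *Let the observations be i.i.d. $\mathcal N(\mu,\Sigma)$ in any dimension, let $f$ be linear with variance $\sigma^2$, and let $m\ge cN$. Suppose that $s$ is a log-concave function of the pilot sum, and that*
$$\log\{1/\mathbb P(\mathcal S)\}\le N^{1/2-\epsilon}$$
*for some fixed $\epsilon\in(0,1/2)$. Let $\mathrm{Piv}^G$ be the pivot of Proposition 1, computed from the pool with the true $\Sigma$. If $\sqrt N(\theta_0-\theta)/\sigma$ is bounded, then*
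$$\mathrm{Piv}(\theta_0)-\mathrm{Piv}^G(\theta_0)\to0$$
*in probability, conditionally on $\mathcal S$.*

Indicators of convex sets are log-concave. Theorem 4 therefore covers thresholding and the selection of the largest means, which are the leading examples in [18]. It applies even when the dimension is too large for $\Sigma$ to be estimated.

### 4.2 Main tool

The classical argument shows by completeness that a similar test has level $\alpha$ given the nuisance statistic. Here there is no finite-dimensional nuisance statistic, and similarity is only approximate. Lemma 2 replaces that argument.

Let the observations be i.i.d. from $P=P_n$, with $\mathbb E_Pf=\theta_0$, $f$ uniformly bounded and $\operatorname{Var}_Pf$ bounded away from zero. Put $\xi=(f-\theta_0)/(\operatorname{Var}_Pf)^{1/2}$ and $\xi_i=\xi(X_i)$. For the lemma and for Theorem 3, define
$$Z_I=\frac1{\sqrt N}\sum_{i\in I}\xi_i,\qquad V=\frac1{\sqrt N}\sum_{i=1}^n\xi_i,\qquad \Omega(z,y)=\exp\Big\{\frac{(y-z)^2}2-\frac{Ny^2}{2n}\Big\}.$$
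Let $\mathrm{Sym}$ denote the average over all $m$-subsets $I$ of $\{1,\dots,n\}$.

**Lemma 2.** *Let $\tau=\tau_n(X_1,\dots,X_n)$ satisfy $|\tau|\le1$ and $\sup_{Q\in\mathcal Q_n(\delta)}|\mathbb E_Q\tau|\to0$ for every $\delta>0$. Let $u$ be smooth and compactly supported, and let $\psi$ be smooth and bounded with bounded derivatives. Then*
$$\mathbb E_P[\tau\,\psi(A)]\to0,\qquad\text{where } A=\mathrm{Sym}\big[s(X_I)\,u(Z_I)\,\Omega(Z_I,V)\big].$$

The statistic $A$ plays the role of $\int u\,dg$ in Proposition 1. The lemma says that every similar test behaves as though it had conditioned on $g$.

## 5. Using the pivot

### 5.1 Selected regression coefficients

Let $X_i=(x_i,y_i)$ be i.i.d., with any number of predictors. Suppose that an algorithm, such as the cross-validated LASSO, selects a set $E$. The target is a coordinate $\beta^{(j)}$ of
$$\beta=\Sigma_E^{-1}\mathbb E[x_Ey],\qquad \Sigma_E=\mathbb E[x_Ex_E'].$$
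Remove $\lfloor N/\log N\rfloor$ observations from the holdout, and use them to compute the empirical versions $\tilde\Sigma$ and $\tilde\beta$. Apply (2.1) to the remaining data, with the default tuning and
$$f(x,y)=\tilde\beta^{(j)}+e_j'\tilde\Sigma^{-1}x_E(y-x_E'\tilde\beta).$$

**Corollary 1.** *Suppose that $|E|$, $\|\Sigma_E^{-1}\|$ and $\mathbb E\|(x_E,y)\|^{2q}$ are bounded for some finite $q>2$. Suppose also that the variance of $e_j'\Sigma_E^{-1}x_E(y-x_E'\beta)$ is bounded away from zero. Then, given $\mathcal S$, $\mathrm{Piv}(\beta^{(j)})$ converges in law to $\mathrm{Unif}(0,1)$ as $N\to\infty$, uniformly over selection rules.*

### 5.2 Computation

Draw $m$-subsets of the pool uniformly at random, and run the algorithm on each. Keep a subset if both its outcome and its window match the observed ones. Stop once $B$ subsets are kept, and use their multiplicities in place of $w_I$ in (2.1). Theorem 2 holds for this version too, since its proof allows any weights.

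**Proposition 2.** *Suppose that Assumption 1 holds with fixed $q$ and $\kappa$, that the tuning is the default one, and that $B\ge N^\epsilon$ for some $\epsilon>0$. Given $\mathcal S$, the Monte Carlo pivot differs from $\mathrm{Piv}(\theta)$ by $o_P(1)$, and the algorithm is run $O_P(B/\mathbb P(\mathcal S))$ times.*

## 6. Conclusion

The pilot data can be reused after any reproducible selection procedure, under a moment condition on the target variable alone. The same pivot dominates splitting, attains the power envelope of similar tests, and matches the Gaussian optimum.

Our results concern scalar targets, and we have not studied finite-sample performance numerically. The constant in Theorem 1 is not optimized, and its proof needs the pool size to be random. Rejection sampling is expensive for very rare outcomes, although the guarantee of Theorem 1 does not deteriorate for them. Efficient samplers for that regime, and an extension of Theorem 3 to unbounded variables, remain open.

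## Appendix: Proofs and supporting results

### A. Proofs for Section 2

**Proof of Proposition 1.** The holdout sum is independent of the pilot, and it splits into $H$ and a residual independent of $H$. Hence $H$ is independent of $(Z,\mathbf R,\mathcal S)$.

Given $(\mathbf R,\mathcal S)$, therefore, $V=Z+H$ with $Z\sim g$ and $H\sim\mathcal N(0,1)$ independent. This gives the first formula for the pivot. By Bayes' rule, it also gives the stated law of $Z$ given $(V,\mathbf R,\mathcal S)$, which is its law given $(\mathbf V,\mathcal S)$. Integrating $\bar\Phi(V-z)/\phi(V-z)$ and $1/\phi(V-z)$ against this law gives the second formula. ∎

### B. Proofs for Section 3

**Proof of Lemma 1.** Scale so that $\sigma=1$. In this proof, $\mathbb P$ and $\mathbb E$ are conditional on $\mathcal S$. Attach to each observation its original index as a label. Let $\xi_1,\dots,\xi_N$ be the values of $f-\theta$ at the holdout positions. Because selection involves only the pilot, two properties hold.

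- **(E)** Given the pilot and $U$, the labelled holdout observations are exchangeable.
- **(I)** Given the pilot, $U$ and all labels, the holdout observations are independent with their original laws. In particular, the $\xi_i$ are centered.

Put $\eta=1/2-1/q$ and $G=\{\hat\sigma\ge1/2\}$. Also put
$$H_j=\frac{\xi_1+\dots+\xi_j}{\hat\sigma\sqrt j},\qquad \hat v_j=\frac1j\sum_{i\le j}\xi_i^2,\qquad d_j=\mathbf 1\{\mathrm{Piv}_j(\theta)\le\alpha\}.$$

*Step 1: the variance.* Let $\bar v\ge1$ be the average variance of the holdout observations. It is a function of the pilot's labels.

Consider any $l\ge k$ holdout positions. The von Bahr–Esseen inequality [2] states that $\mathbb E|\sum Y_i|^p\le2\sum\mathbb E|Y_i|^p$ for independent centered variables and $1\le p\le2$. Apply it through (I), with $p=\min(q/2,2)$. It shows that the average of $\xi_i^2$ over these positions is within $Ck^{-\eta}$, in $L^1$, of the average of the corresponding variances.

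The labels form a sample without replacement, so the latter average is within $Ck^{-1/2}$ of $\bar v$ in $L^2$. The squared average of the last $k$ values $\xi_i$ has expectation at most $\kappa^2/k$. Hence
$$\mathbb E|\hat v_j-\hat\sigma^2|+\mathbb P(G^c)\le Ck^{-\eta}. \tag{B.1}$$

*Step 2: the pivot is a Bayes rule.* Write $z=z_\alpha$, and define
$$\ell_1(h)=(1-\alpha)\frac{\bar\Phi(h)}{\phi(h)}\quad(h\ge z-2L),\qquad \ell_0(h)=\alpha\frac{\Phi(h)}{\phi(h)}\quad(h\le z+2L).$$
The function $\ell_1$ decreases, $\ell_0$ increases, and they agree at $z$. Extend each smoothly and monotonically to $\mathbb R$, so that it becomes constant within one further unit. Since $\bar\Phi(h)/\phi(h)=\int_0^\infty e^{-hx-x^2/2}dx$, this can be done with
$$0\le\ell_d\le\Lambda,\qquad |\ell_d'|,|\ell_d''|\le\Lambda,\qquad \Lambda=Ce^{3L^2}.$$
On the original domains, differentiation gives
$$h\ell_d(h)-\ell_d'(h)=d-\alpha. \tag{B.2}$$

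Let $\mathcal F_j$ be generated by $U$, $W$, the unordered set of labelled observations in the pilot and the first $j$ holdout positions, and the labelled observations at positions $j+1,\dots,N$. Then $\mathcal F_j\subseteq\mathcal F_{j-1}$. For $j\le N-k$, both $\hat\sigma$ and $d_j$ are $\mathcal F_j$-measurable. By Bayes' rule, the pilot equals $I$ with probability proportional to $w_I$ given $\mathcal F_j$.

We claim that, on $G$,
$$d_j\ \text{ minimizes }\ \mathbb E[\ell_d(H_j)\mid\mathcal F_j]\ \text{ over } d\in\{0,1\}. \tag{B.3}$$
If every admissible $H_I$ lies in $[z-2L,z+2L]$, this follows from (2.1), because there $\ell_1-\ell_0=(\bar\Phi-\alpha)/\phi$. If some admissible $H_I$ exceeds $z+2L$, then all of them exceed $z$, by (2.2). In that case $d_j=1$ and $\ell_1(H_I)\le\ell_0(H_I)$ for all admissible $I$. The remaining case is symmetric.

If $d_j=1$, some admissible $H_I$ is at least $z$, so $H_j\ge z-2L$. Similarly, $d_j=0$ implies $H_j\le z+2L$. Thus (B.2) holds at $(d,h)=(d_j,H_j)$. Define
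$$r_j=\mathbb E[\mathbf 1_G\,\ell_{d_j}(H_j)]\in[0,\Lambda].$$

*Step 3: revealing one observation.* Fix $N-2k<j\le N-k$. Put $\zeta=\mathbf 1_G\,\xi_j/\hat\sigma$ and
$$\Delta=\mathbf 1_G\{\ell_{d_j}(H_{j-1})-\ell_{d_{j-1}}(H_{j-1})\}.$$
The decision $d_j$ is $\mathcal F_{j-1}$-measurable. Hence (B.3), applied at $j-1$, gives
$$0\le\bar\Delta:=\mathbb E[\Delta\mid\mathcal F_{j-1}]\le\Lambda.$$

None of $\hat\sigma$, $d_{j-1}$ and $H_{j-1}$ involves the observation at position $j$. So (I) gives $\mathbb E[\zeta\,\ell_{d_{j-1}}(H_{j-1})]=0$. Moreover, $\zeta$ is $\mathcal F_{j-1}$-measurable and $\|\zeta\|_q\le2\kappa$. Hölder's inequality now yields
$$\big|\mathbb E[\zeta\,\ell_{d_j}(H_{j-1})]\big|=\big|\mathbb E[\zeta\bar\Delta]\big|\le2\kappa\,\Lambda^{1/q}(\mathbb E\Delta)^{1-1/q}. \tag{B.4}$$

*Step 4: Taylor expansion.* Write $\ell=\ell_{d_j}$. On $G$, we have $H_j=\sqrt{1-1/j}\,H_{j-1}+\zeta/\sqrt j$. Therefore
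$$\ell(H_{j-1})=\ell(H_j)-\frac{\zeta}{\sqrt j}\ell'(H_j)+R,\qquad |R|\le2\Lambda\min\Big(\frac{\zeta^2}j,\frac{|\zeta|}{\sqrt j}\Big)+\frac{\Lambda|H_{j-1}|}j. \tag{B.5}$$

The variables $d_j$, $H_j$ and $\hat\sigma$ are symmetric in the first $j$ holdout positions. By (E), every bounded function $K$ of these variables satisfies
$$\mathbb E[\zeta K]=\frac{\mathbb E[\mathbf 1_GH_jK]}{\sqrt j},\qquad \mathbb E[\zeta^2K]=\mathbb E\Big[\mathbf 1_G\frac{\hat v_j}{\hat\sigma^2}K\Big]. \tag{B.6}$$
Also, $\mathbf 1_GH_j$ and $\mathbf 1_GH_{j-1}$ have $L^2$ norm at most $2\kappa$. Taking expectations of (B.5) on $G$, and using (B.6), gives
$$0\le\mathbb E\Delta\le r_j-r_{j-1}+C\Lambda/N=\delta_j.$$

Next multiply (B.5) by $\sqrt j\,\zeta$ and take expectations. Since $\min(x,1)\le x^{2\eta}$ and $2+2\eta\le q$, we have $\sqrt j\,\mathbb E|\zeta R|\le C\Lambda N^{-\eta}$. By (B.6), (B.1) and (B.2),
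$$\begin{aligned}\sqrt j\,\mathbb E[\zeta\,\ell(H_{j-1})]&=\mathbb E\Big[\mathbf 1_G\Big\{H_j\ell(H_j)-\frac{\hat v_j}{\hat\sigma^2}\ell'(H_j)\Big\}\Big]+O(\Lambda N^{-\eta})\\&=\mathbb E[d_j]-\alpha+O(\Lambda k^{-\eta}).\end{aligned}$$
Comparing this with (B.4) proves the lemma. ∎

**Proof of Theorem 1.** Average Lemma 1 over the $k$ values of $J$. The average of $\delta_j$ is at most $\Lambda/k+C\Lambda/N\le C\Lambda/k$. By Jensen's inequality, the error is at most
$$C\Lambda\big(\sqrt N\,k^{-1+1/q}+k^{-1/2+1/q}\big).$$
The first term dominates because $k\le N$. ∎

**Proof of Theorem 2.** Let $\vartheta=\theta\sqrt J/\hat\sigma$, so that $\partial_\vartheta H_I=-1$. Let $\mathbb E_\omega$ denote averaging over $I$ with weights proportional to $w_I/\phi(H_I)$, and write $p=\mathrm{Piv}(\theta)$. The logarithmic derivative of $1/\phi(H_I)$ in $\vartheta$ is $-H_I$. Hence
$$\partial_\vartheta p=\mathbb E_\omega\phi(H_I)-\operatorname{Cov}_\omega(H_I,\bar\Phi(H_I))=\mathbb E_\omega\big[\phi(H_I)-H_I\{\bar\Phi(H_I)-p\}\big].$$
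By (2.2), the middle expression is at most $1+2L\le3L$.

The function $h\mapsto\phi(h)-h\{\bar\Phi(h)-p\}$ has the strictly increasing derivative $p-\bar\Phi(h)$. Its unique minimum is therefore at $\bar\Phi(h)=p$, with value $\phi(\Phi^{-1}(p))$. This proves (3.1). The lower bound is strict unless the admissible $H_I$ all coincide.

Thus $\Phi^{-1}(\mathrm{Piv}(\theta))$ increases with slope at least $\sqrt J/\hat\sigma$, which gives the claims about length. ∎

### C. Proofs for Section 4

#### C.1 Supporting results

In C.1 and C.2, the observations are i.i.d. from $P$ as in Section 4.2, and $|\xi|\le M$. Without loss of generality, the random order is the identity. We write $Z$ for the value of $Z_I$ at the pilot.

Let $\mathrm{Sym}_l$ be the average over $m$-subsets of the first $l$ observations. Let $\chi_K$ be a smooth function with values in $[0,1]$, equal to $1$ on $[-K,K]$ and to $0$ outside $[-K-1,K+1]$, with $|\chi_K'|\le2$.

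We use the Hoeffding decomposition $G=\sum_dG^{=d}$ by degree [9]. The noise operator $T_\rho$ keeps each coordinate with probability $\rho$ and otherwise resamples it from $P$. It multiplies $G^{=d}$ by $\rho^d$.

**Lemma 3.** *Let $b(z,y)$ be smooth, with support and derivatives bounded uniformly in $n$. For $m+N/2\le l\le n$,*
$$\mathbb E\sup_y\big|\mathrm{Sym}_l[s(X_I)b(Z_I,y)]-\mathrm{Sym}[s(X_I)b(Z_I,y)]\big|^2\le C(n-l)/n .$$

*Proof.* Let $F$ be a symmetric function of $m$ observations with $|F|\le1$. The Hoeffding decomposition gives
$$\|\mathrm{Sym}_lF\|_2^2=\sum_d\frac{\binom md}{\binom ld}\|F^{=d}\|_2^2 .$$
When $l$ increases by one, the $d$th coefficient decreases by at most $d(m/l)^d/(l+1)$. This is at most $C/n$, because $m/l$ is bounded away from $1$.

Since $\mathrm{Sym}\,F$ is the orthogonal projection of $\mathrm{Sym}_lF$ onto symmetric functions, it follows that
$$\|\mathrm{Sym}_lF-\mathrm{Sym}\,F\|_2^2\le C(n-l)/n.$$
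Apply this, for each $y$, to $s\,b$ and $s\,\partial_yb$. Then use $\sup h^2\le\int(h^2+h'^2)$, which holds for smooth compactly supported $h$. ∎

**Proof of Lemma 2.** Let $\mathbb E_i$ integrate out $X_i$. Call a sequence of symmetric statistics $G$ *regular* if it is uniformly bounded and $\|G-\mathbb E_nG\|_2=O(n^{-1/2})$. Equivalently, $G$ is uniformly bounded and
$$\sum_dd\,\|G^{=d}\|_2^2=O(1).$$
Bounded Lipschitz functions of $V$ and of regular statistics are regular.

Define $\nabla G=\sqrt N\,\mathbb E_n[\xi_nG]$. Then $\nabla V=1$, and $\|\nabla G\|_2=O(1)$ for regular $G$.

We will use a chain rule. Suppose that $\|G_a-\mathbb E_nG_a\|_2=O(n^{-1/2})$ for $a=1,\dots,r$. Suppose also that $\Psi$ has bounded first and second derivatives on a convex set containing the range of $(G_a)$. Expand $\Psi$ around $(\mathbb E_nG_a)$, and use $|\xi|\le M$. This gives
$$\nabla\Psi(G_1,\dots,G_r)=\sum_a\partial_a\Psi(G_1,\dots,G_r)\,\nabla G_a+O_{L^1}(n^{-1/2}). \tag{C.1}$$

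Fix $K\ge1$, and put
$$b(z,y)=u(z)\chi_{K+1}(y)\Omega(z,y),\qquad \bar A=\mathrm{Sym}[s(X_I)b(Z_I,V)],$$
$$\Gamma=\chi_K(V)\psi(\bar A)=\chi_K(V)\psi(A).$$
Let $V^-=V-\xi_n/\sqrt N$ and $\bar A^-=\mathrm{Sym}_{n-1}[s(X_I)b(Z_I,V^-)]$. The latter does not involve $X_n$. By Lemma 3, $\|\bar A-\bar A^-\|_2=O(n^{-1/2})$. Hence $\bar A$ and $\Gamma$ are regular.

*Step 1: $\bar A$ does not vary in the direction of $\xi$.* Let $G$ be regular and vanish when $|V|>K+1$. Put $F=s(X_1,\dots,X_m)\,b(Z,V)$. By symmetry in the $N$ holdout coordinates and (C.1),
$$\mathbb E[(V-Z)FG]=\mathbb E[\nabla(FG)]=\mathbb E[F\nabla G]+\mathbb E[G\,s\,\partial_yb(Z,V)]+o(1).$$
By symmetry in all $n$ coordinates and (C.1),
$$\frac Nn\mathbb E[VFG]=\frac Nn\mathbb E[V\bar AG]=\mathbb E[\nabla(\bar AG)]=\mathbb E[\bar A\nabla G]+\mathbb E[G\nabla\bar A]+o(1).$$
The statistic $\nabla G$ is symmetric in the first $n-1$ coordinates. Replacing $V$ by $V^-$ in $F$ therefore shows that
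$$\mathbb E[F\nabla G]=\mathbb E[\bar A^-\nabla G]+o(1)=\mathbb E[\bar A\nabla G]+o(1).$$
Combining the three displays,
$$\mathbb E[G\nabla\bar A]=\mathbb E\Big[G\,s\,\Big\{\partial_yb(Z,V)-\Big(V-Z-\frac NnV\Big)b(Z,V)\Big\}\Big]+o(1).$$
By the definition of $\Omega$, the expression in braces vanishes when $|V|\le K+1$. Thus $\mathbb E[G\nabla\bar A]\to0$.

Now let $G$ be any regular statistic. Apply (C.1) to $\Gamma$, and apply the preceding conclusion to $G\chi_K(V)\psi'(\bar A)$. Since $\|\chi_K'(V)\|_2\le C/K$, we obtain
$$|\mathbb E[G\nabla\Gamma]|\le\frac CK\|G\|_2+o(1). \tag{C.2}$$
Here and below, $C$ does not depend on $K$.

*Step 2: $\Gamma$ has almost no components involving $\xi$.* Define
$$D\Gamma=\frac{\sqrt N}n\sum_i\mathbb E_i[\xi_i\Gamma].$$
For symmetric $G$, we have $\mathbb E[G\,D\Gamma]=\mathbb E[G\nabla\Gamma]$.

Fix $\rho\in(0,1)$, and let $X^\rho$ be the resampled data. Then
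$$T_\rho D\Gamma=\frac{\sqrt N}{n(1-\rho)}\,\mathbb E\Big[\Gamma(X^\rho)\sum_{i\text{ resampled}}\xi(X^\rho_i)\ \Big|\ X\Big].$$
By Cauchy–Schwarz, this is bounded by $\|\Gamma\|_\infty/\sqrt{1-\rho}$. Hence $G=T_\rho^2D\Gamma$ is regular. Inserting it in (C.2) gives
$$\|T_\rho D\Gamma\|_2^2\le\frac CK\|T_\rho D\Gamma\|_2+o(1),\qquad\text{so}\qquad\limsup_n\|T_\rho D\Gamma\|_2\le\frac CK. \tag{C.3}$$

Decompose $L^2(P)=\mathbb R1\oplus\mathbb R\xi\oplus\mathcal H$ orthogonally. Let $\Gamma_{a,e}$ be the component of $\Gamma$ with $a$ coordinates in $\mathbb R\xi$, $e$ coordinates in $\mathcal H$, and all others constant. By symmetry, for a single symmetric kernel $\gamma$,
$$\Gamma_{a,e}=\sum_{I_1,I_2}\Big(\prod_{i\in I_1}\xi_i\Big)\gamma(X_{I_2}),$$
where the sum is over disjoint sets of sizes $a$ and $e$. The terms are orthogonal.

The operator $D$ annihilates $\Gamma_{0,e}$. For $a\ge1$, it maps $\Gamma_{a,e}$ to $\sqrt N(n-a-e+1)/n$ times the same sum with $|I_1|=a-1$. Counting terms gives
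$$\|D\Gamma_{a,e}\|_2^2=\frac{Na(n-a-e+1)}{n^2}\|\Gamma_{a,e}\|_2^2 .$$
These images are mutually orthogonal, and $N/n$ is bounded away from zero. Fix $d\ge2$ and take $\rho=1-1/d$ in (C.3), so that $\rho^{-2d}\le16$. It follows that
$$\limsup_n\sum_{a\ge1,\ a+e\le d}\|\Gamma_{a,e}\|_2^2\le C/K^2, \tag{C.4}$$
with $C$ independent of $d$.

*Step 3: $\tau$ has almost no other components of low degree.* Let $\rho_0=1/(2+2M^2)$. For each point $y$ of the sample space, define
$$Q_y(dx)=\rho_0\delta_y(dx)+\{1-\rho_0-\rho_0\xi(y)\xi(x)\}P(dx).$$
This is a probability measure with $Q_y\ge P/2$ and $\int\xi\,dQ_y=0$. Consequently, all products $Q_{y_1}\otimes\dots\otimes Q_{y_n}$ lie in $\mathcal Q_n(\delta)$ for a fixed $\delta>0$.

As an operator on $L^2(P)$, the kernel $Q$ fixes $1$, annihilates $\xi$, and multiplies $\mathcal H$ by $\rho_0$. The expectation of $\tau$ under the product law is therefore $\sum_e\rho_0^e\,\tau_{0,e}(y_1,\dots,y_n)$. By hypothesis, this expectation tends to zero uniformly. Taking $L^2$ norms,
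$$\|\tau_{0,e}\|_2\to0\qquad\text{for each fixed }e\ge0. \tag{C.5}$$

*Step 4: conclusion.* Split $\mathbb E[\tau\Gamma]$ into three parts. Degrees above $d$ contribute $O(d^{-1/2})$ for fixed $K$, by regularity. Components with $a=0$ and $e\le d$ contribute $o(1)$, by (C.5). The rest contribute at most $C/K+o(1)$, by (C.4).

Letting $d\to\infty$ gives $\limsup_n|\mathbb E[\tau\Gamma]|\le C/K$. Finally, $\Gamma=\psi(A)$ except on $\{|V|>K\}$, which has probability at most $C/K^2$. Let $K\to\infty$. ∎

#### C.2 Proof of Theorem 3

Choose $P\propto e^{-b_nf}P_n'$ so that $\mathbb E_Pf=\theta_0$. This is possible with $b_n$ of exact order $N^{-1/2}$, because the derivative of the tilted mean is minus the tilted variance. The law $P$ satisfies the conditions of Section 4.2.

The likelihood ratio of the alternative to $P^n$ is $c_ne^{t_nV}$. Here $0<c_n\le1$, and $t_n$ stays in a compact subset of $(0,\infty)$. All probabilities below are under $P^n$, and we rescale so that $f-\theta_0=\xi$.

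Put $\Delta=(\varphi_n^*-\varphi_n)\mathbf 1_{\mathcal S}$, and let $\tau$ be its expectation given the data, over all other randomness. Both tests satisfy (4.1), so $\tau$ satisfies the hypothesis of Lemma 2.

Let $h_n(v)=\mathbb E[\Delta\mathbf 1\{V\ge v\}]$. Then
$$\mathbb E[\Delta e^{t_nV}]=\int t_ne^{t_nv}h_n(v)\,dv.$$
We have $|h_n|\le1$, and Hoeffding's inequality [10] gives $|h_n(v)|\le e^{-cv^2}$ for $v\ge0$. It therefore suffices to prove that, for each fixed $K$,
$$\int_{-K}^K\max\{-h_n(v),0\}\,dv\to0. \tag{C.6}$$

For $R\ge1$, define the nonincreasing random function
$$A_R(v)=\mathrm{Sym}\big[s(X_I)\chi_R(Z_I)\{\bar\Phi(v-Z_I)-\alpha\}\Omega(Z_I,V)\big].$$

*Step 1: our test is nearly the sign of $A_R(V)$.* Write $\mathrm{Sym}'=\mathrm{Sym}_{m+J}$ for the average over the pool. On $\mathcal S\cap\{\hat\sigma>0\}$, we have $\varphi_n^*=\mathbf 1\{A^*\le0\}$, where
$$A^*=e^{-NV^2/(2n)}\,\mathrm{Sym}'\big[w_I\{\bar\Phi(H_I)-\alpha\}e^{H_I^2/2}\big].$$
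We claim that, for every $\eta>0$,
$$\lim_{R\to\infty}\limsup_n\mathbb P(|A^*-A_R(V)|>\eta)=0. \tag{C.7}$$

Let $V'$ be the pool sum of $\xi/\sqrt N$. Then $H_I=H_I^0/\hat\sigma$, where $H_I^0=\sqrt{N/J}\,(V'-Z_I)$. We have $V'-V=o_P(1)$, $J/N\to1$ and $\hat\sigma-1=O_P(k^{-1/2})$.

On the scale of $Z_I$, the window is the cell containing $Z=O_P(1)$ in a grid with mesh $L\hat\sigma$ and a uniform offset. With probability tending to one, it contains $[-R-1,R+1]$ and is contained in $[-3L,3L]$.

Let $A_R^*$ be $A^*$ with $\chi_R(Z_I)$ in place of the window indicator. On $|Z_I|\le R+1$, we have $H_I=V-Z_I+o_P(1)$ uniformly. Tightness of $V$ and Lemma 3 then give $A_R^*-A_R(V)=o_P(1)$.

Next, $H_I^2-(H_I^0)^2=o_P(1)$ uniformly on $|Z_I|\le3L$. With probability tending to one, therefore,
$$|A^*-A_R^*|\le2Y,\qquad Y=\mathrm{Sym}'\big[\mathbf 1\{R<|Z_I|\le3L\}e^{(H_I^0)^2/2}\big].$$
For the actual pilot, $H^0$ is a standardized sum of $J$ variables that are independent of $Z$. Given $Z$, the event $|V'|\le K'$ confines $H^0$ to an interval of length at most $3K'$. On that interval, $e^{h^2/2}\le e^{(K'+3L)^2}$ whenever $|Z|\le3L$. The Berry–Esseen theorem and integration by parts give
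$$\mathbb E[Y\mathbf 1\{|V'|\le K'\}]\le\mathbb P(|Z|>R)\big\{CK'+Ce^{(K'+3L)^2}N^{-1/2}\big\}\le CK'/R^2+o(1).$$
Since $V'$ is tight, Markov's inequality proves (C.7).

*Step 2: $A_R(v)$ is rarely near zero.* Let $R\ge K'$ and $\pi=\mathrm{Sym}[s(X_I)\mathbf 1\{|Z_I|\le K'\}]$. When $|V|\le K'$ and $|v|\le K$, we have $-A_R'(v)\ge c_0\pi$, where $c_0>0$ depends only on $K$ and $K'$. Also,
$$\mathbb P(\mathcal S,\ |Z|\le K',\ \pi\le\delta)=\mathbb E[\pi\mathbf 1\{\pi\le\delta\}]\le\delta.$$
Consequently,
$$\int_{-K}^K\mathbb P(\mathcal S,\ |A_R(v)|\le\eta)\,dv\le2K\Big(\frac C{K'^2}+\delta\Big)+\frac{2\eta}{c_0\delta}. \tag{C.8}$$

*Step 3: a Neyman–Pearson comparison.* Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-\eta]$ and to $1$ on $[\eta,\infty)$. Suppose that $\mathcal S$ occurs, $\hat\sigma>0$, $|A^*-A_R(V)|\le\eta$ and $|A_R(v)|>\eta$. We claim that
$$\Delta\cdot\big[\mathbf 1\{V\ge v\}-\psi(A_R(v))\big]\ge0 .$$

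If the bracket equals $-1$, then $V<v$ and $A_R(V)\ge A_R(v)>\eta$. So $\varphi_n^*=0$ and $\Delta\le0$. If it equals $1$, then $V\ge v$ and $A_R(V)\le A_R(v)<-\eta$. So $\varphi_n^*=1$ and $\Delta\ge0$. Otherwise it is zero. This proves the claim, and hence
$$h_n(v)\ge\mathbb E[\tau\,\psi(A_R(v))]-\mathbb P(\mathcal S,\ |A_R(v)|\le\eta)-\mathbb P(|A^*-A_R(V)|>\eta)-o(1).$$

By Lemma 2, the first term tends to zero for each $v$. Integrate over $[-K,K]$, and use bounded convergence, (C.7) and (C.8). Let $n\to\infty$, $R\to\infty$, $\eta\to0$, $\delta\to0$ and $K'\to\infty$, in this order. This proves (C.6). ∎

#### C.3 Proof of Theorem 4

Condition on $J$; all bounds are uniform in it. Scale so that $\sigma=1$. Use the notation of Section 2.2 for the pool, with $Z$, $H$, $V$ and $g$ defined at $\theta_0$. Write $Z_I$ for the value of $Z$ at the split $I$, and $\mathrm{Sym}'$ for the average over splits of the pool.

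Let $\mathcal W$ be the window on the scale of $Z$. It is a cell of a grid that is independent of the pool and has a uniform offset. With probability tending to one, the mesh lies between $L/2$ and $2L$.

*Step 1: the window is negligible.* The density of $g$ is proportional to
$$e^{-Jz^2/(2m)}\,\mathbb E[s\mid Z=z,\mathbf R].$$
The second factor is log-concave, since marginals of log-concave functions are log-concave [20]. A density of the form $e^{-z^2/(2\lambda)}$ times a log-concave function has variance at most $\lambda$ [3]. Thus every exponential tilt of $g$ has variance at most $m/J$.

Under the true $\theta$, the law of $Z$ given $(\mathbf R,\mathcal S)$ is a tilt of $g$ by a bounded amount. Its mean therefore differs from the mean of $g$ by $O(1)$. If $Z'$ is drawn from $g$, conditionally independently of $Z$, then $\mathbb E[|Z-Z'|\mid\mathcal S]=O(1)$.

The grid separates $Z$ from $Z'$ with probability tending to zero, so $g(\mathcal W^c)=o_P(1)$. By Proposition 1,
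$$\mathrm{Piv}^G(\theta_0)=\frac{\mathbb E[s\,\mathbf 1_{\mathcal W}(Z)\bar\Phi(V-Z)e^{(V-Z)^2/2}\mid\mathbf V]}{\mathbb E[s\,\mathbf 1_{\mathcal W}(Z)e^{(V-Z)^2/2}\mid\mathbf V]}+o_P(1), \tag{C.9}$$
where $\mathcal W$ is held fixed inside the expectations.

*Step 2: re-splitting computes these expectations.* Put $p=\mathbb E[s\mid\mathbf V]$ and $\ell=\log(1/p)$. Let $F$ be a function of the pilot sum and $\mathbf V$, with $|F|\le s$. Let $F_I$ be its value at the split $I$.

Before conditioning on $\mathcal S$, and given $\mathbf V$, the standardized pilot sums of two splits $I,I'$ are standard Gaussian vectors. Their cross-covariance is $\rho$ times the identity, where
$$\rho=\frac{m+J}{mJ}\Big(|I\cap I'|-\frac{m^2}{m+J}\Big).$$
Let $\rho_1=\max\{|\rho|,1/(1+\ell)\}$, and let $F^{=r}$ be the Hermite components of $F$. Gaussian hypercontractivity [12] states that $\sum_r\rho_1^r\|F^{=r}\|_2^2\le\|F\|_{1+\rho_1}^2$ in every dimension. Hence
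$$\begin{aligned}|\operatorname{Cov}(F_I,F_{I'}\mid\mathbf V)|&\le\sum_{r\ge1}|\rho|^r\|F^{=r}\|_2^2\le\frac{|\rho|}{\rho_1}\,p^{2/(1+\rho_1)}\\&\le p^2(1+\ell)\,|\rho|\,e^{2+2\ell|\rho|}.\end{aligned}$$

For independent uniform splits, Hoeffding's inequality for sampling without replacement [10] gives $\mathbb P(|\rho|>x)\le2e^{-cNx^2}$. Whenever $\ell\le\sqrt N$, it follows that
$$\operatorname{Var}(\mathrm{Sym}'F\mid\mathbf V)\le Cp^2(1+\ell)/\sqrt N .$$

Given $\mathbf V$, conditioning on $\mathcal S$ multiplies the law of the unordered pool by $\mathrm{Sym}'[s]/p$. By the last display with $F=s$, this factor is bounded in $L^2$. Moreover,
$$\mathbb P\big(p\le\mathbb P(\mathcal S)/N\mid\mathcal S\big)\le1/N,$$
so $\ell\le N^{1/2-\epsilon}+\log N$ with conditional probability tending to one. By Cauchy–Schwarz, conditionally on $\mathcal S$,
$$\mathrm{Sym}'F-\mathbb E[F\mid\mathbf V]=O_P(pN^{-\epsilon/2}). \tag{C.10}$$

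*Step 3: comparison of the ratios.* Condition also on the grid. Since $H=O_P(1)$ given $\mathcal S$, the window is, with probability tending to one, among the at most three cells that meet $[V-L/2,V+L/2]$. These cells are determined by $\mathbf V$, and on them $|V-z|\le3L$.

Apply (C.10) to each of these cells. Replacing the two expectations in (C.9) by averages over splits changes them by
$$O_P(pe^{5L^2}N^{-\epsilon/2})=o_P(p).$$
The denominator of (C.9) is at least $\mathbb E[s\mathbf 1_{\mathcal W}(Z)\mid\mathbf V]$. This is below $\delta p$ with conditional probability at most $3\delta+o(1)$, because each cell is the window with probability equal to its share of $p$. So the ratio changes by $o_P(1)$.

Finally, replace $V-Z_I$ by $H_I=(V-Z_I)/\hat\sigma$. Uniformly over admissible splits, this multiplies the weights by $1+O_P(L^2/\sqrt k)$ and changes the values of $\bar\Phi$ by $o_P(1)$. The resulting ratio is $\mathrm{Piv}(\theta_0)$. ∎

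### D. Proofs for Section 5

**Proof of Corollary 1.** The removed observations are independent of $\mathcal S$ and of the remaining data. Given them, $f$ is a fixed function, and its mean $\theta$ satisfies
$$\theta-\beta^{(j)}=e_j'(\mathrm{Id}-\tilde\Sigma^{-1}\Sigma_E)(\tilde\beta-\beta)=O_P(\log N/N).$$
With probability tending to one, $f$ satisfies Assumption 1 with fixed constants. Theorem 1 then shows that $\mathrm{Piv}(\theta)$ is asymptotically uniform. By the upper bound in (3.1),
$$|\mathrm{Piv}(\beta^{(j)})-\mathrm{Piv}(\theta)|=O_P(L\log N/\sqrt N)=o_P(1).$$
None of these bounds involves the selection rule. ∎

**Proof of Proposition 2.** The retained subsets are i.i.d., with probabilities proportional to $w_I$. With conditional probability tending to one, the actual split has $|H|\le L$. By (2.2), all admissible weights $e^{H_I^2/2}$ then lie in $[1,e^{5L^2}]$. Chebyshev's inequality bounds the Monte Carlo error by $O_P(e^{5L^2}/\sqrt B)=o_P(1)$.

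Let $\pi_a$ be the average of $s(X_I)\mathbf 1\{W_I=a\}$ over the splits of the pool. The acceptance probability is $\pi_W$. When $|H|\le L$, the window $W$ is one of at most three values determined by the unordered pool, $\hat\sigma$ and $U$. Summing over these values,
$$\mathbb P\big(\mathcal S,\ |H|\le L,\ \pi_W\le\delta\,\mathbb P(\mathcal S)\big)\le\mathbb E\sum_a\pi_a\mathbf 1\{\pi_a\le\delta\,\mathbb P(\mathcal S)\}\le3\delta\,\mathbb P(\mathcal S).$$
Thus $1/\pi_W=O_P(1/\mathbb P(\mathcal S))$ given $\mathcal S$. Given the data, the expected number of runs is $B/\pi_W$, which proves the claim. ∎
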